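\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\sg}{\mathsf g}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
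\DeclareMathOperator{\wid}{wd}

\title[Elastic manifolds in high codimension]{Polynomially Small Roughness Exponents for Elastic Manifolds in High Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the elastic manifold of dimension $d\in\{2,3\}$ and codimension $n$ on a torus, in a Gaussian potential of finite range. Its roughness exponent is predicted to be of order $1/n$, whereas the known upper bound $(4-d)/4$ does not improve with $n$. We prove that, for every fixed large $n$, the roughness exponent is at most $n^{-c}$, where $c>0$ is universal. This holds at every disorder strength and uniformly down to zero temperature. The fluctuation exponent of the free energy is at most $d-2+n^{-c}$, and the lower tail is Gaussian on that scale. The proof uses the convexity of the free energy in the Gaussian disorder to show that the cost of deforming the surface has a log-concave tail. We combine this with an information inequality, which prevents two nearly optimal surfaces that separate at one scale from merging at the next.
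\end{abstract}

\keywords{Elastic manifold, minimal surfaces in random environment, roughness exponent, Gaussian convexity, superconcentration}
\subjclass[2020]{Primary 60K35, 82B44; Secondary 60E15, 60G15}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivations}

An elastic manifold is a map $u$ from a $d$-dimensional lattice to $\R^n$ whose energy is the sum of a Dirichlet energy and a random potential. For $d=1$ it is a directed polymer. For $d=2$ and $n=1$ it models a domain wall in a disordered ferromagnet. Two exponents describe its behaviour at a large scale $L$: heights vary by about $L^\zeta$ and the energy fluctuates by about $L^\chi$. They are expected to satisfy $\chi=2\zeta+d-2$.

When the potential has short-range correlations, $\zeta$ should depend on the codimension. The Flory argument gives the value $(4-d)/(4+n)$. The replica calculation of M\'ezard and Parisi \cite{MP} points to exponents of this kind. The expansion of Balents and Fisher \cite{BF} near $d=4$ predicts that the Flory value is accurate up to a correction exponentially small in $n$. Thus, for $d\ge2$, additional transverse directions should make the surface \emph{flatter}.

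The closest rigorous work is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. For the ground state in a box with zero boundary values, they establish versions of the scaling relation and prove
\begin{equation}\label{eq:DEHP}
\frac{4-d}{4+n}\le\zeta\le\frac{4-d}{4},\qquad d\in\{2,3\},\quad n\ge1 .
\end{equation}
The upper bound comes from Gaussian concentration, that is, from $\chi\le d/2$, and it is the same for all $n$. To lower it one has to prove superconcentration by a power. For rotationally invariant first-passage percolation this was achieved only recently by Basu, Sidoravicius and Sly \cite{BSS}; see also Armstrong and Bou-Rabee \cite{ABR}.

Ben Arous and Kivimae have analysed the M\'ezard--Parisi limit rigorously. They computed the free energy and the phase boundary of the manifold \cite{BK1,BK2}, and the wandering exponents of the polymer \cite{BK3}. In those works $n$ tends to infinity before the length scale does, so they do not bound $\zeta$ at any finite $n$.

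In this paper we keep $n$ fixed and let the length scale be arbitrary. We show that, on the torus, the upper bound in \eqref{eq:DEHP} can be replaced by a negative power of $n$.

\subsection{Main results}

Let $d\in\{2,3\}$, $N\ge2$ and $\Lambda=(\Z/N\Z)^d$. With $\Delta$ the lattice Laplacian, set
\[
A:=N^{-2}-\Delta,\qquad \cA(f,g):=\sum_{v\in\Lambda}f_v\cdot(Ag)_v,\qquad \cA(f):=\cA(f,f).
\]
The mass $N^{-2}$ makes the Gibbs measure normalizable, and it is comparable to the smallest nonzero eigenvalue of $-\Delta$.

Let $b:\R^n\to[0,\infty)$ be nonzero, radial, Lipschitz and supported in the ball of radius $r/2$. Given independent white noises $\xi=(\xi_v)_{v\in\Lambda}$ on $\R^n$, define
\[
V_v(x):=\int b(x-y)\,\xi_v(\mathrm dy),\qquad H(u):=\tfrac12\cA(u)-\sum_{v\in\Lambda}V_v(u_v),\qquad u:\Lambda\to\R^n .
\]
This is the smoothed white noise disorder of \cite{DEHP}. At inverse temperature $\beta>0$ we put
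\[
Z:=\int e^{-\beta H(u)}\,\mathrm du,\qquad \mu(\mathrm du):=Z^{-1}e^{-\beta H(u)}\,\mathrm du,\qquad B:=\beta^{-1}+r^2+\|b\|_{L^2}.
\]

\subsubsection{Height fluctuations}

\begin{theorem}\label{thm:height}
There are universal constants $c_0>0$ and $n_0$ with the following property. For each $n\ge n_0$ there is $C_n<\infty$ such that, with $\eps=n^{-c_0}$, for $d\in\{2,3\}$, all $N,\beta,b$ and all $v,w\in\Lambda$,
\[
\E\,\mu\big(|u_v-u_w|^2\big)\le C_nB\,|v-w|^{\eps},\qquad \E\,\mu\big(|u_v|^2\big)\le C_nB\,N^{\eps}.
\]
\end{theorem}

In terms of exponents, $\zeta\le\frac12n^{-c_0}$. The first bound is uniform in $N$, so it passes to every infinite-volume limit of the gradient field.

\begin{remark}
The quantity $B$ stays bounded as $\beta\to\infty$. In this limit $\mu$ converges to the point mass at the minimizer of $H$, which is almost surely unique by \cite[Lemma 2.6]{KP}. By Fatou's lemma, Theorem~\ref{thm:height} also holds for the ground state, with $B=r^2+\|b\|_{L^2}$.
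\end{remark}

\subsubsection{Fluctuations of the free energy}

\begin{theorem}\label{thm:energy}
In the setting of Theorem~\ref{thm:height}, let $X:=\beta^{-1}(\log Z-\E\log Z)$ and $s_N:=C_nB\,N^{d-2+\eps}$. Then, for every $t\ge0$,
\[
\P(|X|\ge ts_N)\le2e^{-t},\qquad \P(X\le-ts_N)\le e^{-t^2/2}.
\]
\end{theorem}

Hence $\chi\le d-2+n^{-c_0}$. For a two-dimensional surface, the Gaussian concentration bound $N$ improves to $N^{n^{-c_0}}$.

\begin{remark}
We do not reach the predicted order $1/n$: the constant $c_0$ given by the proof is small, and we have not optimized it. The proof also uses translation invariance of the torus, so it does not cover the zero boundary condition under which \eqref{eq:DEHP} was established.
\end{remark}

\subsection{Main ideas of the proofs}

\subsubsection{Convexity in the frame of the surface}
The free energy is convex in the Gaussian disorder. By the tilt symmetry of the model, it is also jointly convex in the disorder and the surface, once the disorder is viewed from a sample $u$ of $\mu$. Pr\'ekopa's theorem then shows that, for any set $\cE$ of deformations, the free energy cost of moving from $u$ into $u+\cE$ has a log-concave tail after a Gumbel smoothing. Therefore a deformation that is cheap with small probability is moderately cheap with overwhelming probability (Proposition~\ref{prop:amplify}).

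The change of frame is the analogue of the gauge transformation in spin glasses. For recent uses of log-concavity in that field, see \cite{CHI}. A related use of Gaussian convexity is Chen's lower tail inequality \cite{Chen}, which Liu and Xie \cite{LX} applied to polymer partition functions and their limits. We use it for the lower tail in Theorem~\ref{thm:energy}.

\subsubsection{Separated surfaces cannot merge}
Suppose that the height grows faster than $L^{\eps/2}$. As in multiscale arguments such as \cite{BSS}, we work near an extremal scale $L_0$. There the small-scale roughness is summable. We prove two implications about a competitor of $u$.
\begin{enumerate}
\item If it differs from $u$ at scale $L$ by a relative amount $f$, then it avoids $u$ entirely on a fraction about $f$ of the small cells of an $L$-box (Proposition~\ref{prop:free}). Otherwise the contact points would form a good quadrature rule for the difference.
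\item If it is cheap and avoids $u$ on a fraction $f$ of the cells, then it differs from $u$ at scale $2L$ by a relative amount about $\sqrt f$ (Proposition~\ref{prop:apart}).
\end{enumerate}

The second implication is the core of the proof. The position of $u$ at scale $2L$ carries an amount of information proportional to $n$, up to powers of $\eps$. Suppose that a cheap competitor with nearly the same position avoids $u$ on a set of cells. Then that position remains nearly optimal when those cells are resampled, so they carry little information. By Proposition~\ref{prop:amplify} such a set can be found wherever the information is located, which is a contradiction.

Since $f\mapsto\sqrt f$ is a contraction in logarithmic coordinates, the two implications can be iterated without accumulating losses. This matters for $d=2$, where the energy scale may grow only like $L^\eps$ and more than $1/\eps$ scales must be crossed. A competitor created cheaply far below $L_0$ is thus still displaced at scale $L_0$, where such a displacement is expensive.

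\subsection{Structure of the paper}
Section~\ref{sec:convex} contains the convexity and resampling inequalities. Section~\ref{sec:prelim} collects consequences of the tilt symmetry. Theorem~\ref{thm:height} is proved in Section~\ref{sec:height}, and Theorem~\ref{thm:energy} in Section~\ref{sec:energy}.

\medskip\noindent\textbf{Notation.}
The substitution $u\mapsto\sqrt\beta\,u$ replaces $(\beta,r,\|b\|_{L^2})$ by $(1,\sqrt\beta\,r,\beta\|b\|_{L^2})$, and so it replaces $B$ by $\beta B$. \emph{We therefore take $\beta=1$ from now on}, and write $F=F(\xi):=\log Z$.

Under $\P$, the surface $u$ is sampled from $\mu$ given $\xi$. The variable $G$ is an independent standard Gumbel variable, so $\P(G\le t)=\exp(-e^{-t})$ and $\P(G\ge0)>\frac12$. For $S\subset\Lambda$, the noise $\xi^S$ is obtained by replacing $(\xi_v)_{v\in S}$ with a fresh copy, independent of everything else. We write $\E_S,\P_S$ for integration over that copy, and $\E_SF:=\E_SF(\xi^S)$.

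We set $Q_L:=\{v\in\Lambda:|v|_\infty\le L\}$ and fix a unit vector $\be\in\R^n$. Dyadic numbers are $1,2,4,\dots$. The constants $c,C$ are universal and may change from line to line. In particular, they do not depend on $n$.

\section{Gaussian convexity and the cost of a deformation}\label{sec:convex}

For a Borel set $\cE\subset(\R^n)^\Lambda$ of deformations, define
\[
q_\cE:=\mu(u+\cE),\qquad \Gamma_\cE:=G-\log q_\cE .
\]

\subsection{Log-concavity of the cost}

\begin{lemma}\label{lem:lc}
The law of $u$ under $\P$ is log-concave. For every $\cE$, the function $t\mapsto\P(\Gamma_\cE\ge t)$ is log-concave.
\end{lemma}

\begin{proof}
We may assume that $\cE$ has positive measure. For a potential $W$, set
\[
U_\cE(u,W):=\log\int_\cE\exp\Big(\sum_v\big(W_v(\eta_v)-W_v(0)\big)-\tfrac12\cA(\eta)-\cA(u,\eta)\Big)\mathrm d\eta ,
\]
and write $U$ when $\cE$ is the whole space. By H\"older's inequality, these functions are jointly convex in $(u,W)$.

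Fix $u$ and take $W_v=V_v(u_v+\cdot)$. The density of $\mu$ at $u$ is then $e^{-U}$, and $\mu(u+\cE)=e^{U_\cE-U}$. Moreover, $W$ has the law of $V$, whatever $u$ is. The substitution $y=G+U$ gives $\P(\Gamma_\cE\ge t)=\int\Psi(u,t)\,\mathrm du$, where
\[
\Psi(u,t)=\E\int_\R\exp\big(-y-e^{U-y}\big)\mathbf 1_{\{y\ge t+U_\cE\}}\,\mathrm dy
=\E\Big[e^{-U}\big(1-\exp(-e^{U-U_\cE-t})\big)\Big]
\]
and $U,U_\cE$ are evaluated at $(u,V)$.

Expand the white noises in an orthonormal basis and keep finitely many terms. The first integrand is log-concave in $u$, $t$, $y$ and the Gaussian coefficients. Marginals of log-concave functions are log-concave \cite{Pre}, so the truncated $\Psi$ is log-concave. As the truncation is removed, $e^U$ and $e^{U_\cE}$ converge in $L^1$, while $e^{-U}$ stays bounded in $L^2$ by Jensen's inequality. Hence $\Psi$ is a pointwise limit of log-concave functions. Integrating in $u$ proves the second claim. Letting $t\to-\infty$ shows that the density of $u$ is log-concave.
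\end{proof}

\begin{proposition}\label{prop:amplify}
Suppose that $\P(q_\cE\ge e^{-x})\ge\delta>0$ and $x\ge\log(4/\delta)$. Then, for all $t\ge0$,
\[
\P(\Gamma_\cE\ge t)\le2e^{-\delta t/(12x)},\qquad \P(q_\cE\le e^{-t})\le4e^{-\delta t/(12x)} .
\]
\end{proposition}

\begin{proof}
We have $\P(\Gamma_\cE<2x)\ge\delta\,\P(G<x)\ge\delta/2$ and $\P(\Gamma_\cE<-x)\le\P(G<-x)\le\delta/4$. So the nonnegative convex function $-\log\P(\Gamma_\cE\ge t)$ increases by at least $\delta/4$ on $[-x,2x]$. It is therefore at least $\delta(t-2x)/(12x)$ for every $t$, which gives the first bound. The second follows by restricting to $\{G\ge0\}$.
\end{proof}

\subsection{A resampling inequality}

We call a deformation $\eta$ \emph{free} on $S\subset\Lambda$ if $|\eta_v|>r$ for every $v\in S$. The next lemma is in the spirit of the van den Berg--Kesten inequality \cite{vdBK}. It says that a competitor which is free on $S$ can only benefit, in law, from resampling $S$. For deterministic $\phi:\Lambda\to\R^n$, put
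\[
Z^\phi(\mathcal B;\xi):=\int_{\mathcal B}\exp\big(\cA(\phi,u')-\tfrac12\cA(\phi)-H(u')\big)\,\mathrm du',\qquad \sm:=F+G .
\]

\begin{lemma}\label{lem:resample}
Suppose that every $\eta\in\cE$ is free on $S$. Then, for every $t\in\R$, almost surely,
\[
\P\big(Z^\phi(u+\cE;\xi)\ge e^{\sm-t}\,\big|\,u,\sm,\xi_{S^c}\big)\le\P_S\big(Z^\phi(u+\cE;\xi^S)\ge e^{\sm-t}\big).
\]
\end{lemma}

\begin{proof}
The joint law of $(u,\sm,\xi)$ is $\exp(-H(u)-\sm-e^{-\sm}Z)\,\mathrm du\,\mathrm d\sm\,\P(\mathrm d\xi)$. Fix $u$, $\sm$ and $\xi_{S^c}$. For $v\in S$, split $\xi_v$ into its restriction to the ball of radius $r/2$ around $u_v$ (the near noise) and the rest (the far noise). Then $H(u)$ does not depend on the far noise, and $Z^\phi(u+\cE;\xi)$ does not depend on the near noise.

Fix the near noise as well. The far noise then has density proportional to $\exp(-e^{-\sm}Z)$ with respect to white noise. Under white noise, $Z$ and $Z^\phi(u+\cE;\xi)$ are limits of their conditional expectations given the far noise of finitely many disjoint sets. Since $b\ge0$, these conditional expectations are increasing functions of independent variables. By Harris' inequality \cite{Har}, the two limits are associated. Weighting by $\exp(-e^{-\sm}Z)$ therefore does not increase the probability that $Z^\phi(u+\cE;\xi)\ge e^{\sm-t}$. The unweighted probability is the right-hand side.
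\end{proof}

\section{Preliminaries for the elastic manifold}\label{sec:prelim}

\subsection{Tilt symmetry}

For $\phi:\Lambda\to\R^n$, let $\tau_\phi\xi$ be the noise whose potential is $V_v(\cdot+\phi_v)$. It has the law of $\xi$ and agrees with $\xi$ outside $\supp\phi$. Let $\mu^\phi$ be the probability measure proportional to $e^{\cA(\phi,\cdot)}\mu$. Let $u^\phi$ be a sample of it, independent of $u$ given $\xi$.

A change of variables shows that $u^\phi-\phi$ is a sample of the Gibbs measure of $\tau_\phi\xi$, so under $\P$ it has the law of $u$. It also shows that $Z^\phi(\cdot\,;\xi)$ has total mass $e^{F(\tau_\phi\xi)}$, that is,
\begin{equation}\label{eq:tilt}
\log\mu\big(e^{\cA(\phi,\cdot)}\big)=\tfrac12\cA(\phi)+D(\phi),\qquad D(\phi):=F(\tau_\phi\xi)-F(\xi),\qquad \E D(\phi)=0 .
\end{equation}
This is the statistical tilt symmetry, which also underlies \cite{DEHP}.

For $\psi:\Lambda\to\R$, define $Y_\psi(u):=\sum_v(A\psi)_vu_v\in\R^n$. Take $\phi=t\psi\be$ in \eqref{eq:tilt}. The second derivative in $t$ of the left side is a Gibbs variance whose law does not depend on $t$. Hence
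\begin{equation}\label{eq:sumrule}
\E\Var_\mu(\be\cdot Y_\psi)=\cA(\psi).
\end{equation}
If $\cA(\psi)\le1$ and $t>0$, Jensen's inequality in \eqref{eq:tilt} gives
\begin{equation}\label{eq:legendre}
|\mu(\be\cdot Y_\psi)|\le\frac t2+\frac1t\max_\pm|D(\pm t\psi\be)| .
\end{equation}

Consider a linear statistic $X=\nu(u):=\sum_v\nu_vu_v$ with real coefficients. Its law is rotation invariant, and it is log-concave by Lemma~\ref{lem:lc}. We write
\[
\|X\|^2:=\E(\be\cdot X)^2=n^{-1}\E|X|^2 .
\]
Paouris' inequality \cite{Pao} states that $(\E|X|^p)^{1/p}\le C(\sqrt n+p)\|X\|$ for $p\ge1$. By log-concavity in dimension one, $\|\be\cdot X\|_{L^p}\le Cp\|X\|$ and the median of $|\be\cdot X|$ is at least $c\|X\|$. Consequently, for $k$ such statistics,
\begin{equation}\label{eq:max}
\E\max_i|X_i|\le C(\sqrt n+\log k)\max_i\|X_i\|,\qquad \E\max_i|\be\cdot X_i|\le C\log(2k)\max_i\|X_i\| .
\end{equation}

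The influence of a set $S\subset\Lambda$ is measured by
\[
\sigma(S):=\sup_{p\ge1}p^{-1}\|F-\E_SF\|_{L^p}.
\]
It is subadditive, and $\sigma(S')\le2\sigma(S)$ for $S'\subset S$. Gaussian concentration gives $\sigma(S)\le CB|S|^{1/2}$. If $\xi'$ has the law of $\xi$ and agrees with $\xi$ outside $S$, then
\begin{equation}\label{eq:two}
\|F(\xi')-F(\xi)\|_{L^p}\le2\|F-\E_SF\|_{L^p}\le2p\,\sigma(S).
\end{equation}
Combining \eqref{eq:sumrule}, \eqref{eq:legendre}, \eqref{eq:two} and the Efron--Stein inequality, we obtain
\begin{equation}\label{eq:ES}
\|Y_\psi\|^2\le C\cA(\psi)\big(1+\sqrt k\,\sigma(Q_L)\big)\quad\text{if $\supp\psi$ is covered by $k$ translates of $Q_L$.}
\end{equation}

\begin{lemma}\label{lem:cost}
\begin{enumerate}
\item Let $\cA(\psi)=1$, $x\ge1$, $t>0$ and $\cE=\{\eta:|Y_\psi(\eta)|^2\ge tn\}$. Then
\[
\P(q_\cE\ge e^{-x})\le64x/t+e^{-x}.
\]
\item For any $\cE$, if $\P(u^\phi-u\in\cE)\ge\frac12$, then $\P\big(q_\cE\ge e^{-8\cA(\phi)-3}\big)\ge\frac18$.
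\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Markov's inequality given $\xi$, it suffices to show that the event $\mu^{\otimes2}(u'-u\in\cE)\ge e^{-2x}$ has probability at most $64x/t$. Let $\sg$ be a standard Gaussian vector in $\R^n$, and set
\[
X:=\E_\sg\log\mu^{\otimes2}\big(\cosh(\theta\,\sg\cdot Y_\psi(u'-u))\big)\ge0,\qquad\theta:=8x/\sqrt{tn}.
\]
By symmetry and \eqref{eq:tilt}, $\E X=\theta^2n$. On the event in question, restrict $\mu^{\otimes2}$ to $\{u'-u\in\cE\}$ and apply Jensen's inequality. This gives $X\ge-2x-1+\frac12\theta\sqrt{tn}\ge x$, and Markov's inequality concludes.

(2) With probability at least $\frac14$ we have $\mu^\phi(u+\cE)\ge\frac14$. The variable $X':=\log\mu\big((\mathrm d\mu^\phi/\mathrm d\mu)^2\big)$ is nonnegative, and its mean is $\cA(\phi)$ by \eqref{eq:tilt}. So $X'\le8\cA(\phi)$ with probability at least $\frac78$. Finally, $q_\cE\ge\mu^\phi(u+\cE)^2e^{-X'}$ by Cauchy--Schwarz.
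\end{proof}

\subsection{Decomposition over scales}

Our main quantity is
\[
K(L):=1+\sup\big\{\|Y_\psi\|^2:\ \cA(\psi)\le1,\ \supp\psi\subset Q_L\big\},\qquad a(L):=L^{2-d}K(L),\qquad L\ge1 .
\]
Heuristically, $K(L)\approx L^\chi$ and $a(L)\approx L^{2\zeta}$. The function $K$ is constant for $L\ge N/2$. For a universal $p_0\ge1$,
\begin{equation}\label{eq:doubling}
K(L)\le K(2L)\le2^{p_0}K(L),\qquad K(L)\le CBL^{d/2}.
\end{equation}
The last bound follows from \eqref{eq:ES}. For the doubling bound, let $\psi$ be supported in $Q_{2L}$. Then $\sum_v\psi_v^2\le CL^2\cA(\psi)$, by the Poincar\'e inequality if $Q_{2L}\ne\Lambda$ and by the mass term otherwise. A $C/L$-Lipschitz partition of unity therefore splits $\psi$ into boundedly many functions of energy at most $C\cA(\psi)$, each supported in a translate of $Q_L$.

We recover heights from $K$ by a finite-range decomposition, in the manner of Bauerschmidt \cite{Bau}. Write $A=(4d+1)(1-\cos\theta)$ with $\theta\in(0,\pi/2]$, in the sense of functional calculus. For dyadic $\ell$, set
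\[
\Phi_\ell:=\Big(\frac{\sin(\ell\theta/2)}{\ell\sin(\theta/2)}\Big)^6,\qquad \sC_\ell:=A^{-1}(\Phi_\ell-\Phi_{2\ell}),\qquad u^{(\ell)}:=A\sC_\ell u .
\]
Then $u=\sum_\ell u^{(\ell)}$ and $\nu(u^{(\ell)})=Y_{\sC_\ell\nu}(u)$. The operator $\sC_\ell$ is a polynomial in $A$ of degree less than $6\ell$, and $|\sC_\ell|\le C\ell^2(1+\ell^2A)^{-4}$. Summing over Fourier modes gives
\begin{equation}\label{eq:kernel}
|A\sC_\ell^2(v,w)|\le C\ell^{2-d}\min(1,N/\ell)^2\,\mathbf 1_{\{|v-w|_\infty\le12\ell\}},\qquad
\cA\big(\sC_\ell(\delta_v-\delta_w)\big)\le C\ell^{-d}|v-w|^2 .
\end{equation}
With \eqref{eq:doubling}, this yields
\begin{equation}\label{eq:increments}
\|u^{(\ell)}_v\|\le C\sqrt{a(\ell)}\min(1,N/\ell),\qquad \|u^{(\ell)}_v-u^{(\ell)}_w\|\le C\sqrt{a(\ell)}\min(1,|v-w|/\ell).
\end{equation}
Now use \eqref{eq:max} and dyadic chaining, starting from mesh $\min(t,\ell)$. For $t\ge1$ we get
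\begin{equation}\label{eq:chain}
\E\max_{\substack{v,w\in Q_L\\|v-w|_\infty\le t}}|u^{(\ell)}_v-u^{(\ell)}_w|\le C\sqrt{n\,a(\ell)}\,\min\Big(1,\frac t\ell\Big)\log\Big(2+\frac L{\min(t,\ell)}\Big).
\end{equation}
The same bound holds for $\be\cdot u^{(\ell)}$ without the factor $\sqrt n$. Summing over dyadic $\ell$,
\begin{equation}\label{eq:osc}
\E\osc_{Q_L}u\le C\sqrt n\,h(L),\qquad \E\osc_{Q_L}(\be\cdot u)\le Ch(L),\qquad h(L):=\sum_\ell\sqrt{a(\ell)}\log\Big(1+\frac L\ell\Big),
\end{equation}
where $\osc_Qu:=\max_{v,w\in Q}|u_v-u_w|$.

\subsection{A local scaling relation}

Fix a smooth function $\vartheta$ supported in $[-\frac12,\frac12]^d$, with $\vartheta(x)=x_1$ on $[-\frac14,\frac14]^d$. For $C\le L\le N/20$ we have $\cA(\vartheta(\cdot/L))\asymp L^{d-2}$. Let $\psi_L$ be the positive multiple of $\vartheta(\cdot/L)$ with $\cA(\psi_L)=1$. Then $A\psi_L$ is supported in $Q_L$ and bounded by $CL^{-1-d/2}$. Set
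\[
Y_{L,z}:=Y_{\psi_L(\cdot-z)},\qquad \kappa(L):=\|Y_{L,0}\|^2,\qquad \cH(L):=L^{d-2}\big(h(L)+r\big)^2 .
\]
The last quantity is defined for all $L\ge1$.

The next lemma is a local form of the inequality $\chi\le2\zeta+d-2$ of \cite{DEHP}. As there, two surfaces are separated by a shift in one coordinate. Log-concavity supplies the exponential tail.

\begin{lemma}\label{lem:scaling}
Let $\phi_L:=C_1(h(L)+r)\,\vartheta(\cdot/L)\,\be$, with $C_1$ a large universal constant, so that $\cA(\phi_L)\le C\cH(L)$.
\begin{enumerate}
\item For $C\le L\le N/20$, there is a deterministic cube $I\subset Q_L$ of radius at least $cL$ on which $u^{\phi_L}-u$ is free with probability at least $0.99$.
\item For all $L\ge1$, $\sigma(Q_L)\le C(B+\cH(L))$.
\item For $C\le L\le N/20$, $K(L)\le C\big(1+\sqrt{\cH(L)\kappa(L)}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\phi=\phi_L$.

(1) Take $200$ cubes of radius at least $cL$ in $Q_{L/4}$ whose projections on the first axis are at mutual distance at least $cL$. By \eqref{eq:osc}, the oscillation of $\be\cdot(u^\phi-\phi-u)$ on $Q_L$ is at most $Ch(L)$ with probability at least $0.995$. If $C_1$ is large, then on this event the values of $\be\cdot(u^\phi-u)$ on different cubes differ by more than $2r$. So $u^\phi-u$ is free on all cubes but at most one. Averaging over the cubes gives $I$.

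(2) First let $C\le L\le N/20$, and let $\cE$ be the set of deformations free on $I$. By (1), Lemma~\ref{lem:cost}(2) and Proposition~\ref{prop:amplify},
\[
\P(\Gamma_\cE\ge t)\le2e^{-ct/(1+\cH(L))}.
\]
Lemma~\ref{lem:resample} with zero tilt gives $\P(F(\xi^I)<F+G-t)\le\P(\Gamma_\cE>t)$. Restrict to $\{G\ge0\}$ and use that $(\xi,\xi^I)$ is exchangeable. We get
\[
\P\big(|F(\xi^I)-F|>t\big)\le8e^{-ct/(1+\cH(L))}.
\]
Thus $\sigma(I)\le C(1+\cH(L))$, and boundedly many translates of $I$ cover $Q_L$. Larger $L$ follow by covering, since $\cH$ is increasing. If $L$ or $N$ is bounded, use $\sigma(S)\le CB|S|^{1/2}$.

(3) The derivative of $t\mapsto D(t\phi)$ is the mean of $\cA(\phi,\cdot)$ under the Gibbs measure of $\tau_{t\phi}\xi$. Hence $\E|D(\phi)|\le\sqrt{\cA(\phi)\kappa(L)}$. Choose $x=C(1+\sqrt{\cH(L)\kappa(L)})$ so that $|D(\phi)|+|G|+1\le x$ with probability at least $0.995$.

By (1), $\mu^\phi(u+\cE)\ge\frac12$ with probability at least $0.98$. So $Z^\phi(u+\cE;\xi)\ge e^{\sm-x}$ with probability at least $0.975$. By Lemma~\ref{lem:resample}, $F(\tau_\phi\xi^I)\ge F+G-x$ with at least the same probability. Removing the tilt and $G$, we get $F(\xi^I)\ge F-2x$ with probability at least $0.97$. By exchangeability,
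\[
\P\big(|F(\xi^I)-F|\le2x\big)\ge0.94 .
\]

If $\phi'$ is supported in $I$, then $(\tau_{\phi'}\xi,\xi^I)$ has the law of $(\xi,\xi^I)$. Therefore $\P(|D(\phi')|\le4x)\ge0.88$. Now let $\cA(\psi)\le1$ and $\supp\psi\subset I$. Use \eqref{eq:legendre} with $t=\sqrt x$, together with \eqref{eq:sumrule} and Chebyshev's inequality. This gives $|\be\cdot Y_\psi|\le8\sqrt x$ with probability at least $0.76-\frac19>\frac12$. The median bound then yields $\|Y_\psi\|^2\le Cx$. So $K(cL)\le Cx$, and \eqref{eq:doubling} finishes the proof.
\end{proof}

\section{Height fluctuations in high codimension}\label{sec:height}

Let $\eps=n^{-c_0}$ and
\[
\Theta:=\max_{L\text{ dyadic}}K(L)\,L^{-(d-2+\eps)} .
\]
Our goal is the bound
\begin{equation}\label{eq:goal}
\Theta\le C_nB .
\end{equation}
Let $L_0\le N$ attain the maximum, and put $K_0:=K(L_0)\ge\Theta$.

Throughout this section we assume, for a contradiction, that $\Theta/B$ exceeds a sufficiently large constant depending only on $n$. By \eqref{eq:doubling}, both $K_0$ and $L_0$ are then as large as we wish in terms of $n$. By the choice of $n_0$, we may also take $\eps$ smaller than any given universal constant. Since $a(\ell)\le\Theta\ell^\eps$, Lemma~\ref{lem:scaling}(2) gives, for all $L\ge1$,
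\begin{equation}\label{eq:standing}
h(L)+r\le C\eps^{-2}\sqrt{\Theta L^\eps},\qquad \cH(L)+\sigma(Q_L)\le C\eps^{-4}\Theta L^{d-2+\eps}.
\end{equation}

We call a dyadic $L$ \emph{admissible} if $n\le L\le2^{-10}L_0$. For such $L$ we identify $Q_{10L}$ with a subset of $\Z^d$. An \emph{$\ell$-cell} is a set $z+\{0,\dots,\ell-1\}^d$ with $z\in\ell\Z^d$. The proof rests on two propositions, which are proved in Subsections~\ref{sub:free} and~\ref{sub:apart}.

\begin{proposition}\label{prop:free}
Let $L$ be admissible and $0<f\le\eps$. Let $M\in[f^{-5},2f^{-5})$ be dyadic, and assume $M^d\le\sqrt n$. Let $\cZ\subset Q_{5L}$ have at most $n$ points, and let $\phi$ satisfy $\max_v|\phi_v|\le f\sqrt{nK_0L^{2-d}}$. Then, with probability at least $1-\eps^3$, the deformation $\eta=u^\phi-u$ has the following property. If
\[
\max_{z\in\cZ}|Y_{L,z}(\eta)|\ge\eps^{-8}f\sqrt{nK_0},
\]
then $\eta$ is free on at least $fM^d$ of the $(L/M)$-cells contained in $Q_{7L}$.
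\end{proposition}

\begin{proposition}\label{prop:apart}
There is a universal $c_1>0$ such that the following holds. Let $L$ be admissible, let $\ell\le\eps L$ be dyadic, and let $0<f\le1$. Assume that
\begin{equation}\label{eq:nlarge}
\sqrt n\ge\eps^{-6}\Big(\frac L\ell\Big)^d\frac{K_0}{f\kappa(L)} .
\end{equation}
Let $\cE$ be the set of $\eta$ that are free on at least $f(L/2\ell)^d$ of the $\ell$-cells contained in $Q_{4L}$ and satisfy
\[
|Y_{L,z}(\eta)|^2\le c_1fn\kappa(L)\qquad\text{for all }z\in\ell\Z^d\cap Q_{5L}.
\]
Then $\P(q_\cE\ge e^{-K_0})<\eps^3$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Given \eqref{eq:goal}, both bounds follow by summing \eqref{eq:increments} over $\ell$. It remains to derive a contradiction from the assumption above.

\medskip\noindent\textbf{Step 1: Choice of the scales.}
Let $R:=\eps^{-p_1}$, where $p_1$ is a large universal constant fixed in Step~3. Put $L_j:=2^{-j}L_0$ and $\gamma_j:=K_0/K(L_j)$, and let $J$ be the first index with $\gamma_J\ge R$. By the maximality of $L_0$ and \eqref{eq:doubling}, we have $2^{\eps j}\le\gamma_j\le2^{p_0j}$. Hence
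\[
11<J\le\eps^{-2},\qquad 2^{-J}\le R^{-1/p_0},\qquad \gamma_j\le2^{p_0}R\quad\text{for }j\le J .
\]
The scales $L_{10},\dots,L_J$ are admissible. Lemma~\ref{lem:scaling}(3) and \eqref{eq:standing} give
\begin{equation}\label{eq:kappa}
\kappa_j:=\kappa(L_j)\ge\eps^5\gamma_j^{-2}K_0,\qquad10\le j\le J .
\end{equation}

We claim that
\begin{equation}\label{eq:cheap}
\cH(L_J)\le C\eps^{-4}R^{-1/(2p_0)}K_0 .
\end{equation}
The term $L_J^{d-2}r^2\le K_0B/\Theta$ is negligible. So, by the definition of $h$, it suffices to check that, for dyadic $\ell$,
\[
L_J^{d-2}a(\ell)\le K_0R^{-1/(2p_0)}\max\big\{(\ell/L_J)^{\eps/2},\ \ell/L_J\big\}.
\]
For $d=3$, the left side is at most $K_02^{-J}(\ell/L_J)^\eps$, which is enough. For $d=2$, we have the two bounds
\[
K(\ell)\le K_0(\ell/L_J)^\eps,\qquad K(\ell)\le K_0R^{-1}\max(1,\ell/L_J)^{p_0},
\]
and we take their geometric mean with weight $1/(2p_0)$ on the second. This proves \eqref{eq:cheap}.

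Define $f_J:=\eps$ and $f_j:=\eps^{11}\gamma_j^{-1}\sqrt{f_{j+1}}$ for $11\le j<J$. Then
\[
\log\frac1{f_j}\le23\log\frac1\eps+\sum_{i=0}^{J-j-1}2^{-i}\log\gamma_{j+i}.
\]
The two upper bounds on $\gamma_j$ give, respectively,
\begin{equation}\label{eq:f}
f_j\ge c\,\eps^{23}R^{-2}\quad\text{for all }j,\qquad f_{11}\ge c\,\eps^{23}.
\end{equation}
The second bound does not involve $R$. Let $M_j\in[f_j^{-5},2f_j^{-5})$ be dyadic, and put $\ell_j:=L_j/M_j$.

The numbers $1/f_j$, $M_j$ and $K_0/\kappa_j$ are all bounded by a power of $1/\eps$ that depends only on $p_1$. Since $n=\eps^{-1/c_0}$, every condition on $n$ used below holds once $c_0$ is small in terms of $p_1$.

\medskip\noindent\textbf{Step 2: Following a cheap competitor upwards.}
For $11\le j\le J$, let $\cF_j$ be the set of $\eta$ that are free on at least $f_jM_j^d$ of the $\ell_j$-cells in $Q_{7L_j}$. For $10\le j<J$, let
\[
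\cD_j:=\Big\{\eta:\ \max_{z\in\cZ_j}|Y_{L_j,z}(\eta)|^2>c_1f_{j+1}n\kappa_j\Big\},\qquad \cZ_j:=\ell_{j+1}\Z^d\cap Q_{5L_j}.
\]

Take $\phi=\phi_{L_J}$ and $\eta=u^\phi-u$. By Lemma~\ref{lem:scaling}(1), $\eta\in\cF_J$ with probability at least $0.99$. For $11\le j<J$, \eqref{eq:standing} shows that $\phi$ satisfies the hypothesis of Proposition~\ref{prop:free} at scale $L_j$. By \eqref{eq:kappa},
\[
\big(\eps^{-8}f_j\big)^2nK_0=\eps^6\gamma_j^{-2}f_{j+1}nK_0\le c_1f_{j+1}n\kappa_j .
\]
So, outside an event of probability $J\eps^3\le\eps$, the implication $\eta\in\cD_j\Rightarrow\eta\in\cF_j$ holds for all these $j$. Therefore, with probability at least $\frac12$,
\begin{equation}\label{eq:union}
\eta\in\cD_{10}\cup\bigcup_{j=10}^{J-1}\big(\cF_{j+1}\setminus\cD_j\big).
\end{equation}

Put $x_0:=\eps^{-5}R^{-1/(2p_0)}K_0$. By \eqref{eq:cheap}, $x_0\ge8\cA(\phi)+3+\log J$. Lemma~\ref{lem:cost}(2) now shows that, with probability at least $\frac18$, one of the sets $\cE$ in the union \eqref{eq:union} has $q_\cE\ge e^{-x_0}$.

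\medskip\noindent\textbf{Step 3: The contradiction.}
For large $p_1$ we have $x_0\le K_0$. Apply Proposition~\ref{prop:apart} with $(L,\ell,f)=(L_j,\ell_{j+1},f_{j+1})$. It shows that the sets $\cF_{j+1}\setminus\cD_j$ account for probability at most $J\eps^3\le\eps$.

By \eqref{eq:kappa} and \eqref{eq:f}, we have $|\cZ_{10}|\le\eps^{-C}$ and $c_1f_{11}\kappa_{10}\ge\eps^CK_0$, where $C$ does not depend on $p_1$. A union bound over $\cZ_{10}$ and Lemma~\ref{lem:cost}(1), with $x=2x_0$, give
\[
\P\big(q_{\cD_{10}}\ge e^{-x_0}\big)\le\eps^{-C}\big(R^{-1/(2p_0)}+e^{-x_0}\big),
\]
again with $C$ independent of $p_1$. Fix $p_1$ so large that the first term is at most $\eps$. The second is at most $\eps$ because $K_0$ is large. We obtain $\frac18\le3\eps$, which is false. This proves \eqref{eq:goal}.
\end{proof}

\subsection{A displaced surface is free on many cells}\label{sub:free}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
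Put $\ell:=L/M$ and $\bar a:=K_0L^{2-d}$, so that $a(t)\le\Theta t^\eps\le\bar a\,(t/L)^\eps$ for dyadic $t$. For $z\in\cZ$, let $g_z:=L^{1-d/2}A\psi_L(\cdot-z)$. This function is supported in $Q_{6L}$, it satisfies $|g_z|\le CL^{-d}$, and
\[
Y_{L,z}(\eta)=L^{d/2-1}\sum_vg_z(v)\eta_v .
\]
We consider the $\ell$-cells that meet $Q_{6L}$. There are at most $CM^d$ of them, and they lie in $Q_{7L}$. A \emph{configuration} consists of a point $z\in\cZ$, a set $T$ of cells, and a site $v_i\in i$ for each $i\in T$. Its quadrature error is the signed measure
\[
\nu:=\sum_{i\in T}\sum_{v\in i}g_z(v)\,(\delta_v-\delta_{v_i}).
\]

\medskip\noindent\textbf{Step 1: A uniform quadrature bound.}
We show that
\begin{equation}\label{eq:quad}
\E\max_\nu|\nu(u)|\le C\eps^{-4}\sqrt{n\bar a}\,M^{-1/4}\log M\le C\eps^{-4}f\sqrt{n\bar a}.
\end{equation}
We treat each $u^{(t)}$ separately. For $t\ge L/\sqrt M$, \eqref{eq:chain} gives
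\[
\E\max_\nu|\nu(u^{(t)})|\le C\sqrt{n\,a(t)}\,(\ell/t)\log M.
\]
These terms add up to at most $C\sqrt{n\bar a}\,M^{-1/2}\log M$.

Now let $t<L/\sqrt M$, and write $\omega_t:=\log(2LM/t)$. Move each $v_i$, within its cell, to a neighbouring point of the lattice of mesh $\max(1,t/M)$. By \eqref{eq:chain}, this changes the expected maximum by at most $C\sqrt{n\,a(t)}\,M^{-1}\omega_t$. The number of configurations that remain is at most $n\exp(CM^d\omega_t)\le\exp(C\sqrt n\,\omega_t)$.

Fix one of them, and split $\nu$ into the part made of the $\delta_v$ and the part made of the $\delta_{v_i}$. Each part $\nu'$ is carried by at most $Ck$ of the $t$-cells, and has total variation at most $C/k$ on each of them. Here $k=(L/t)^d$ for the first part and $k=(L/\max(t,\ell))^d$ for the second, so $k\ge M$ in both cases. By \eqref{eq:kernel}, $\cA(\sC_t\nu')\le Ct^{2-d}/k$. Then \eqref{eq:ES} and \eqref{eq:standing} give
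\[
\|\nu'(u^{(t)})\|^2\le Ct^{2-d}k^{-1}\big(1+\sqrt k\,\sigma(Q_{7t})\big)\le C\eps^{-4}\,\bar a\,(t/L)^\eps M^{-1/2}.
\]
By \eqref{eq:max}, scale $t$ contributes at most $C\eps^{-2}\sqrt{n\bar a}\,(t/L)^{\eps/2}M^{-1/4}\omega_t$, including the rounding error. Summing over $t$ proves \eqref{eq:quad}.

\medskip\noindent\textbf{Step 2: Contact points as quadrature nodes.}
Suppose that $\eta$ is free on fewer than $fM^d$ of our cells. Let $T$ be the set of the other cells, which is not empty. Choose $v_i\in i$ with $|\eta_{v_i}|\le r$ for each $i\in T$. Then $|\eta|\le r+\osc_{Q_{7L}}\eta$ on $Q_{7L}$. Hence, for every $z\in\cZ$,
\[
\Big|\sum_vg_z(v)\eta_v\Big|\le\max_\nu|\nu(\eta)|+Cr+Cf\osc_{Q_{7L}}\eta .
\]
Write $\eta=(u^\phi-\phi)-u+\phi$, and recall that $u^\phi-\phi$ has the law of $u$. Note also that $r\le\sqrt{\bar a}\le f\sqrt{n\bar a}$. By \eqref{eq:quad}, \eqref{eq:osc} and \eqref{eq:standing}, the right side has mean at most $C\eps^{-4}f\sqrt{n\bar a}$. By Markov's inequality, it is smaller than $\eps^{-8}f\sqrt{n\bar a}$ with probability at least $1-\eps^3$. Multiplying by $L^{d/2-1}$ gives the claim.
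\end{proof}

\subsection{A cheap surface that is free on many cells is displaced}\label{sub:apart}

We need two facts. The first is the bound of McMullen \cite{McM} and Vitale \cite{Vit} on the Wills functional. Let $\varphi$ be the density of $s\sg$, where $s>0$ and $\sg$ is a standard Gaussian vector in $\R^n$. Then, for every nonempty compact convex $\cK\subset\R^n$,
\begin{equation}\label{eq:wills}
\int_{\R^n}\sup_{z\in\cK}\varphi(o-z)\,\mathrm do\le\exp\Big(\frac1s\,\E\sup_{z\in\cK}\sg\cdot z\Big).
\end{equation}

The second is a pointwise form of the chain-rule inequality behind Shearer's lemma \cite{CGFS}.

\begin{lemma}\label{lem:shearer}
Let $X_0,\dots,X_k$ be independent, and let $O$ have a positive conditional density given them. Write $p(\cdot\mid\cdot)$ for its conditional densities. For $1\le i\le k$ and $S\subset\{1,\dots,k\}$, put
\[
\iota_i:=\log\frac{p(O\mid X_0,\dots,X_i)}{p(O\mid X_0,\dots,X_{i-1})},\qquad \iota(S):=\log\frac{p(O\mid X_0,\dots,X_k)}{p(O\mid X_j,\ j\notin S)} .
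\]
Then $\E\exp\big(\sum_{i\in S}\iota_i-\iota(S)\big)=1$.
\end{lemma}

\begin{proof}
The expectation equals
\[
\int\E\Big[p(o\mid X_j,\ j\notin S)\prod_{i\in S}\frac{p(o\mid X_0,\dots,X_i)}{p(o\mid X_0,\dots,X_{i-1})}\Big]\mathrm do .
\]
Integrate out the $X_i$ with $i\in S$, in decreasing order of $i$. Each factor of the product integrates to one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apart}]
Suppose that $\P(q_\cE\ge e^{-K_0})\ge\eps^3$. The box $W:=[-L,L)^d\cap\Z^d$ contains $\supp\psi_L$ and consists of $k:=(2L/\ell)^d\ge1/\eps$ cells. We number these cells, and identify a set of cells with its union. Put $c_2:=22^{-3}$, $c_1:=c_2/160$, and
\begin{gather*}
Y:=Y_{L,0},\qquad \bar Y:=\mu(Y),\qquad \kappa:=\kappa(L),\qquad \rho^2:=c_1fn\kappa,\\
s^2:=\eps^{-5}K_0,\qquad x:=k^2s^2,\qquad\lambda:=n\kappa/s^2 .
\end{gather*}
By \eqref{eq:standing} and \eqref{eq:nlarge},
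\begin{equation}\label{eq:param}
\sigma(W)\le C\eps s^2,\qquad f\lambda\ge\frac{k\sqrt n}{8\eps}.
\end{equation}
Moreover, \eqref{eq:nlarge} and $\kappa\le K_0$ give $k\le\sqrt n$, and they show that $f\kappa\ge K_0/\sqrt n$ is as large as we wish. We call an event \emph{likely} if its probability is at least $1-C2^{-k}$.

\medskip\noindent\textbf{Step 1: Competitors for all weights at once.}
Let $\mathcal W$ be the set of probability vectors on the cells of $W$ that are proportional to a nonnegative integer vector of sum at most $2k$. Then $|\mathcal W|\le8^k$. For a set $S$ of cells and $w\in\mathcal W$, let
\[
\cE_S:=\{\eta:\ \eta\text{ is free on }S,\ |Y(\eta)|\le\rho\},\qquad \cE^w:=\bigcup_{S:\,w(S)\ge c_2f}\cE_S .
\]

Let $\eta\in\cE$. Any cell of $W$ is mapped onto any given cell in $Q_{4L}$ by a translation $z\in\ell\Z^d\cap Q_{5L}$. There are at most $(11L/\ell)^d\le6^dk$ such translations. On average over $z$, the cells on which $\eta(\cdot+z)$ is free thus have $w$-mass at least $c_2f$. So $\cE$ is covered by at most $6^dk$ translates of $\cE^w$. By translation invariance,
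\[
\P\big(q_{\cE^w}\ge e^{-2K_0}\big)\ge\eps^3/(6^dk).
\]
Proposition~\ref{prop:amplify} improves this to $\P(q_{\cE^w}\le e^{-x})\le4e^{-ck/\eps^2}\le16^{-k}$. A union bound over $\mathcal W$ shows that the following event is likely:
\begin{equation}\label{eq:allw}
\text{for every }w\in\mathcal W\text{ there is }S\text{ with }w(S)\ge c_2f\text{ and }q_{\cE_S}\ge2^{-k}e^{-x}\ge e^{-2x}.
\end{equation}
The inequality $q_{\cE_S}\ge e^{-2x}$ is inherited by all subsets of $S$.

\medskip\noindent\textbf{Step 2: The position stays nearly optimal after resampling.}
Define the set of nearly optimal positions and its width by
\[
\cK(\xi):=\big\{z\in\R^n:\ y\cdot z\le\log\mu(e^{y\cdot Y})+5x\ \text{ for all }y\in\R^n\big\},\qquad \wid(\xi):=\E_\sg\sup_{z\in\cK(\xi)}\sg\cdot z .
\]
This set is compact and convex. By Jensen's inequality, it contains the conditional mean $\mu(Y\mid\mathcal B)$ whenever $\mu(\mathcal B)\ge e^{-5x}$. Taking $y=t\sg$ with $t=\sqrt{x/n}$ in \eqref{eq:tilt}, we get
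\[
\wid(\xi)\le t^{-1}\big(5x+x/2+\E_\sg D(t\psi_L\sg)\big).
\]
By \eqref{eq:two} and \eqref{eq:param}, for each $S$, the two events
\begin{equation}\label{eq:exceptional}
\wid(\xi^S)>7\sqrt{nx},\qquad F(\xi^S)>F+x
\end{equation}
each have probability at most $Ce^{-cx/\sigma(W)}\le64^{-k}$.

Call $S$ \emph{good} if
\begin{equation}\label{eq:good}
\P_S\Big(\wid(\xi^S)\le7\sqrt{nx},\ \ \operatorname{dist}\big(\bar Y,\cK(\xi^S)\big)\le2\rho\Big)\ge\tfrac12\,4^{-k}.
\end{equation}
Here $\bar Y$ is computed from the original noise $\xi$, and goodness depends on $\xi$ only. We claim that the following three events are likely.
\begin{itemize}
\item $|G|\le x$ and $|Y(u)-\bar Y|\le\rho$. This holds because $\E|Y(u)-\bar Y|^2=n$ by \eqref{eq:sumrule}, and $\rho^2/n$ is as large as we wish.
\item Every $S$ with $Z^0(u+\cE_S;\xi)\ge e^{\sm-3x}$ satisfies $\P_S\big(Z^0(u+\cE_S;\xi^S)\ge e^{\sm-3x}\big)\ge4^{-k}$. By Lemma~\ref{lem:resample}, a given $S$ violates this with probability at most $4^{-k}$.
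\item For every $S$, the union of the events \eqref{eq:exceptional} has $\P_S$-probability at most $\frac124^{-k}$. This follows from Markov's inequality.
\end{itemize}

Suppose that all three occur and that $q_{\cE_S}\ge e^{-2x}$. Then $Z^0(u+\cE_S;\xi)\ge e^{\sm-3x}$. So, with $\P_S$-probability at least $\frac124^{-k}$, the width bound holds and the Gibbs measure of $\xi^S$ gives mass at least $e^{-5x}$ to $u+\cE_S$. The corresponding conditional mean of $Y$ lies in $\cK(\xi^S)$ and within $\rho$ of $Y(u)$. Hence $S$ is good. With \eqref{eq:allw}, we conclude that the following event is likely:
\begin{equation}\label{eq:allgood}
\text{for every }w\in\mathcal W\text{ there is }S\text{ with }w(S)\ge c_2f\text{ all of whose subsets are good.}
\end{equation}

\medskip\noindent\textbf{Step 3: Good sets carry little information.}
Let $O:=\bar Y+s\sg$, with $\sg$ independent of everything else, so that $p(o\mid\xi)=\varphi(o-\bar Y)$. We use the notation of Lemma~\ref{lem:shearer}, with $X_0=\xi_{W^c}$ and $X_i$ the noise in the $i$-th cell. Since $\sqrt{nx}/s=k\sqrt n$, the bound \eqref{eq:wills} shows that
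\[
\pi_S(o):=e^{-7k\sqrt n}\,\E_S\Big[\mathbf 1_{\{\wid(\xi^S)\le7\sqrt{nx}\}}\sup_{z\in\cK(\xi^S)}\varphi(o-z)\Big]
\]
has integral at most one. It depends only on $\xi_{S^c}$, and therefore
\begin{equation}\label{eq:ref}
\E\big[\pi_S(O)/p(O\mid\xi_{S^c})\big]\le1 .
\end{equation}

Let $\hat z$ be the point of $\cK(\xi^S)$ nearest to $\bar Y$. Then
\[
\log\frac{\varphi(O-\hat z)}{\varphi(O-\bar Y)}=\frac{\sg\cdot(\hat z-\bar Y)}s-\frac{|\hat z-\bar Y|^2}{2s^2}.
\]
For good $S$, let $y_S$ be the $\P_S$-mean of $\hat z-\bar Y$ conditioned on the event in \eqref{eq:good}. For other $S$, set $y_S=0$. Then $y_S$ is a function of $\xi$ with $|y_S|\le2\rho$, so
\begin{equation}\label{eq:gauss}
\E\exp\big(-\sg\cdot y_S/s-2\rho^2/s^2\big)\le1 .
\end{equation}
For good $S$, Jensen's inequality gives
\[
\frac{\pi_S(O)}{p(O\mid\xi)}\ge\tfrac12\,4^{-k}\exp\Big(-7k\sqrt n+\frac{\sg\cdot y_S}s-\frac{2\rho^2}{s^2}\Big).
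\]
Apply Markov's inequality at level $e^{2k}$ to \eqref{eq:ref}, \eqref{eq:gauss} and Lemma~\ref{lem:shearer}, and take a union bound over the $2^k$ sets $S$. It follows that the event
\begin{equation}\label{eq:little}
\sum_{i\in S}\iota_i\le\frac{4\rho^2}{s^2}+7k\sqrt n+9k\le\frac{c_2}{40}f\lambda+16k\sqrt n\qquad\text{for every good }S
\end{equation}
is likely.

\medskip\noindent\textbf{Step 4: The whole box carries much information.}
With $\mathcal L:=p(O\mid\xi_{W^c})/\varphi(O)$, we have
\[
\sum_{i=1}^k\iota_i=\frac{|\bar Y|^2}{2s^2}+\frac{\sg\cdot\bar Y}s-\log\mathcal L,\qquad \E[\mathcal L\mid\xi]=\E_W\exp\big(\bar Y\cdot\bar Y'/s^2\big),
\]
where $\bar Y'$ is the Gibbs mean of $Y$ for the noise $\xi^W$. Apply \eqref{eq:tilt} and Jensen's inequality to $\xi^W$, with $\phi=\psi_L\bar Y/2$. This gives
\[
\bar Y\cdot\bar Y'\le\tfrac14|\bar Y|^2+2\big(F(\tau_\phi\xi^W)-F(\xi^W)\big).
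\]
Given $\xi$, the shift $\phi$ is deterministic and supported in $W$. So the two free energies have the same law under $\P_W$. By Cauchy--Schwarz and \eqref{eq:param},
\[
\E\big[\mathcal L\,e^{-|\bar Y|^2/(4s^2)}\big]\le\E\,e^{4|F-\E_WF|/s^2}\le2 .
\]
Hence it is likely that $\log\mathcal L\le|\bar Y|^2/(4s^2)+k$.

Next, $\E|\bar Y|^2=n(\kappa-1)$ by \eqref{eq:sumrule}, and $\E|\bar Y|^4\le\E|Y(u)|^4\le C(n\kappa)^2$. By the Paley--Zygmund inequality, with probability at least $c$ we have both $|\bar Y|^2\ge n\kappa/2$ and $\sg\cdot\bar Y\ge0$. Since $k$ is large, there is an outcome for which \eqref{eq:allgood} and \eqref{eq:little} hold and
\[
\Sigma:=\sum_{i=1}^k\iota_i^+\ge\frac\lambda8-k\ge\frac\lambda{10}.
\]

For this outcome, the integers $\lfloor2k\iota_i^+/\Sigma\rfloor$ have sum between $k$ and $2k$. They define $w\in\mathcal W$ with $w_i\le2\iota_i^+/\Sigma$. Take $S$ from \eqref{eq:allgood}, and apply \eqref{eq:little} to its subset $\{i\in S:\iota_i>0\}$. We obtain
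\[
\frac{c_2}{20}f\lambda\le\frac{w(S)\,\Sigma}2\le\sum_{i\in S}\iota_i^+\le\frac{c_2}{40}f\lambda+16k\sqrt n .
\]
For small $\eps$ this contradicts \eqref{eq:param}.
\end{proof}

\section{Application to the free energy}\label{sec:energy}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
By \eqref{eq:goal}, we have $a(\ell)\le C_nB\ell^\eps$ for all dyadic $\ell$. After enlarging $C_n$, this gives $\cH(N)\le C_nBN^{d-2+\eps}$. Lemma~\ref{lem:scaling}(2) then gives a bound of the same form on $\sigma(\Lambda)$. In other words,
\[
\|F-\E F\|_{L^p}\le p\,C_nBN^{d-2+\eps},\qquad p\ge1 .
\]
Enlarging $C_n$ again, we obtain the first inequality of the theorem and the bound $\Var F\le s_N^2$.

For the lower tail, truncate the expansion of the white noises as in Lemma~\ref{lem:lc}. This exhibits $F$ as a limit in probability of convex functions of finite-dimensional Gaussian vectors. A nonconstant limit of this kind has the law of a convex function of one standard Gaussian variable. This follows from the closure lemma of Liu and Xie \cite[Lemma 2.6]{LX} and the representation of \cite{FMP}, restated in \cite[Lemma 2.5]{LX}. For square-integrable convex functions of Gaussian variables, Chen's inequality \cite[Theorem 3]{Chen} states that
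\[
\P\big(F-\E F\le-t\sqrt{\Var F}\big)\le e^{-t^2/2},\qquad t>0 .
\]
Together with $\Var F\le s_N^2$, this is the second inequality.
\end{proof}

\end{document}
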